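\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}

\def\cC{\mathcal C}
\def\cE{\mathcal E}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cS{\mathcal S}
\def\cX{\mathcal X}
\def\cY{\mathcal Y}
\def\fa{\mathfrak a}
\def\PP{\mathbb P}
\def\RR{\mathbb R}
\def\ep{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Constant scalar curvature K\"ahler metrics\\ on non-ruled surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}
In \cite{Calabi}, E. Calabi asked for a canonical metric in each K\"ahler class. He introduced extremal metrics, whose main examples are the metrics of constant scalar curvature (cscK metrics), and a parabolic flow designed to find them. Chen and He \cite{CH} used this flow to produce cscK metrics on a toric del Pezzo surface, as a step towards an existence theory on K\"ahler surfaces. Their work on the flow has recently been extended by Li, Wang and Zheng \cite{LWZ}. In this paper we solve the existence problem, in terms of intersection numbers of curves, for all K\"ahler classes on all surfaces which are neither rational nor ruled.

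The Yau-Tian-Donaldson conjecture predicted that a cscK metric exists when every nontrivial degeneration has positive Donaldson-Futaki invariant. After the work of Chen-Cheng \cite{CC}, Li \cite{Li}, Boucksom-Jonsson \cite{BJ}, Darvas-Zhang \cite{DZ} and Mesquita-Piccione and Witt Nystr\"om \cite{MW}, Trusiani \cite{Tr1, Tr2} proved that existence is equivalent to \emph{uniform} K-stability. A five-dimensional example of Liu \cite{Liu} shows that uniformity cannot simply be dropped. Uniform K-stability asks that an infimum over an infinite-dimensional set be positive, and it does not say where to look for an obstruction. On toric surfaces Donaldson \cite{Do1, Do2} went further: when there is no cscK metric, there is a piecewise linear obstruction, which belongs to a finite-dimensional family. Our first result is a theorem of this kind without any symmetry.

Throughout the paper $X$ is a compact K\"ahler surface of nonnegative Kodaira dimension and $K=c_1(K_X)\in H^{1,1}(X,\RR)$. Every extremal metric on $X$ is cscK. If $K=0$, each K\"ahler class contains a Ricci flat metric by Yau's theorem, so we assume $K\neq0$. Then each ray of K\"ahler classes contains exactly one class $L$ with
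\begin{equation}\label{norm}
L^2=2K\cdot L .
\end{equation}
We call such a class \emph{normalized}. A \emph{model} is a composition $\mu:Y\to X$ of blowups of points. We use the same letter for a class and its pullback.

\begin{defi}\label{D-poly}
A polygonal family is a nonzero family of divisors $Z_\tau=\sum_{i=1}^n z_i(\tau)E_i$, $\tau\geq0$, on a model $Y$ such that $P_\tau=L-Z_\tau$ is nef for all $\tau$. Here the $E_i$ are distinct irreducible curves, and the $z_i$ are continuous, convex, piecewise affine functions which vanish for large $\tau$. With $D_\tau=\sum_{z_i(\tau)>0}E_i$, we put
\begin{equation}\label{M}
\cM(Z)=\int_0^\infty\Big(2(K_Y+D_\tau)\cdot P_\tau-P_\tau^2\Big)d\tau .
\end{equation}
\end{defi}

By \eqref{norm} the integrand vanishes once $Z_\tau=0$.

\begin{theo}\label{T-1}
A normalized K\"ahler class $L$ contains a cscK metric if and only if $\cM(Z)>0$ for every polygonal family $Z$.

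Moreover, given a compact set of normalized K\"ahler classes, there are an integer $k$ and finitely many reduced curves $C\subset X$ with the following property. For $L$ in this set, it suffices to test the families with at most $k$ affine pieces which are supported on the total transform of one of these curves in its minimal log resolution. The classes containing a cscK metric form a locally semialgebraic subset of the K\"ahler cone.
\end{theo}

A polygonal family with rational breakpoints and rational values there is a test configuration, and $\cM/L^2$ is the slope of the K-energy along it. So Theorem \ref{T-1} is the Yau-Tian-Donaldson statement with no uniform constant, provided that the finitely many parameters of a test configuration are allowed to be real. We do not assert that rational parameters suffice.

Calabi originally hoped to find an extremal metric in every K\"ahler class. Chen and Cheng \cite{CC} call a manifold on which this is true a \emph{Calabi dream manifold}, and they ask which surfaces have this property. They observed that a surface with ample canonical bundle and no curve of negative self-intersection has it. On the other hand, Ross \cite{Ross} found unstable classes on surfaces of general type, and Panov and Ross \cite{PR} showed that any exceptional divisor of arithmetic genus at least two gives rise to such classes.

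Call a reduced curve \emph{negative definite} if the intersection matrix of its components is negative definite. Such a curve can be contracted to finitely many normal singular points. We say that the curve is \emph{log canonical} if these singularities are. They are then quotient singularities, simple elliptic singularities, cusps, or finite quotients of the last two \cite[\S4.1]{KM}.

\begin{theo}\label{T-2}
Suppose that $X$ is minimal. Then every K\"ahler class on $X$ contains a cscK metric if and only if every negative definite curve on $X$ is log canonical.

More precisely, a normalized class $L$ contains a cscK metric whenever the support of the negative part in the Zariski decomposition of $L-K$ is log canonical.
\end{theo}

The first assertion is also true when $K=0$, since both of its sides then hold. The existence problem on geometrically ruled surfaces is well understood, see \cite{Calabi, ACGT}, so Theorem \ref{T-2} answers the question of Chen and Cheng for the remaining minimal surfaces. The second assertion was known when $L-K$ is nef, through the J-equation \cite{Chen, LSY, CC}.

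When Calabi's hope fails, Theorem \ref{T-1} locates the boundary of the set of cscK classes. We work out one case.

\begin{theo}\label{T-3}
Suppose that $X$ is minimal and that its irreducible curves of negative self-intersection are smooth and pairwise disjoint. A normalized K\"ahler class $L$ contains a cscK metric if and only if each of these curves $\Gamma$ satisfies
\begin{equation}\label{wall}
2g(\Gamma)-2<L\cdot\Gamma+\sqrt{\tfrac83\,|\Gamma^2|\,(L\cdot\Gamma)} .
\end{equation}
\end{theo}

Inequality \eqref{wall} is the slope inequality of Ross and Thomas \cite{RT} for $\Gamma$, and the new point is that it is sufficient. For example, let $X$ be a properly elliptic surface of Picard number two over a curve of genus $g$, with a section of negative self-intersection. The section is the only negative curve. If $g\leq1$, every K\"ahler class contains a cscK metric. If $g\geq2$, the cscK classes are cut out by the single inequality \eqref{wall}.

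\begin{rem}
In all the cscK classes found above, the weak Calabi flow converges to a cscK metric in the distance $d_1$, by \cite{BDL1, BDL2}. We do not treat rational and ruled surfaces, which include the examples of \cite{CH}. On non-minimal surfaces we prove Theorem \ref{T-1}, but not the classification in Theorem \ref{T-2}.
\end{rem}

The analytic input of the paper is the uniform correspondence, quoted as Theorem \ref{T-YTD}. Several other ideas are borrowed. Flag ideals are from \cite{RT, Odaka}, and slicing a test configuration by the parameter $\tau$ is the test curve construction of Ross and Witt Nystr\"om \cite{RW}. Formula \eqref{M} is a surface version of the entropy formula of Xia \cite{Xia} and the decomposition formula of Hattori \cite{Hattori}, and we prove it directly. The necessity of log canonicity adapts an argument of Odaka \cite{Odaka}. Zariski decompositions were used for the J-equation on surfaces in \cite{DMS, KS}. The main new steps are a degree bound for destabilizing curves, a regularity theorem for minimizers of $\cM$, and a pointwise lower bound for the integrand of \eqref{M}.

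The paper is organized as follows. Section 2 collects the facts we need about surfaces and K-stability. In Section 3 we express uniform K-stability through $\cM$. In Section 4 we show that its failure produces a minimizer of $\cM$ on one of finitely many models. In Section 5 we show that the minimizer can be taken polygonal, and prove Theorem \ref{T-1}. Theorems \ref{T-2} and \ref{T-3} are proved in Section 6. The appendix deals with surfaces which carry holomorphic vector fields.

\section{Preliminary}
Divisors have real coefficients. Let $Y$ be a compact K\"ahler surface. The intersection form on $H^{1,1}(Y,\RR)$ has exactly one positive direction. The \emph{positive cone} is the component of $\{\alpha^2>0\}$ which contains the K\"ahler classes, and its elements are big. Every pseudoeffective class has a Zariski decomposition $\alpha=P+N$, where $N$ is the least effective divisor such that $P=\alpha-N$ is nef. The support of $N$ is negative definite and orthogonal to $P$, and $N$ depends continuously on $\alpha$ in the big cone. In particular, a pseudoeffective class which is nonnegative on all curves is nef. See \cite{Lamari, Boucksom}.

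Let $C$ be a negative definite curve. A divisor supported on $C$ which is nonpositive on every component of $C$ is effective. We call this the \emph{negativity lemma}. It implies that the orthogonal projection onto $C^\perp$ preserves effective divisors and nef classes. Here $C^\perp$ is the space of classes orthogonal to all components of $C$. The projection does not decrease squares.

For an irreducible curve $E$ on a model $Y$, let $A(E)=1+\ord_E(K_{Y/X})$ be its log discrepancy. There is a constant $C_1$ such that the Lelong numbers of any closed positive $(1,1)$-current $T$ on $X$ are at most $C_1L\cdot[T]$, and such that every curve $\Gamma\subset X$ satisfies
\begin{equation}\label{C1}
1\leq C_1L\cdot\Gamma,\qquad |K\cdot\Gamma|\leq C_1L\cdot\Gamma,\qquad \mathrm{mult}_p\Gamma\leq C_1L\cdot\Gamma .
\end{equation}
It can be chosen uniformly for $L$ in a compact set. By Skoda's integrability theorem, if the Lelong numbers of $T$ are at most $\lambda$, then the generic Lelong number of $\mu^*T$ along $E$ is at most $\lambda A(E)$. In particular, an effective divisor on a smooth surface whose multiplicities are at most one gives a log canonical pair.

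A \emph{flag ideal} is an ideal $\fa=\fa_0+t\fa_1+\dots+(t^l)$ on $X\times\PP^1$, cosupported in $\{t=0\}$, where $0\neq\fa_0\subset\fa_1\subset\cdots$ are coherent ideals on $X$. Let $\cX$ be its normalized blowup. Given an integer $r>0$, write $\fa\mathcal O_\cX=\mathcal O(-r\cE)$ and $\cL=L-\cE$. We call $(\fa,r)$ a \emph{test configuration} if $\cL+c\cX_0$ is nef for large $c$, where $\cX_0=\sum b_FF$ is the central fibre. For normalized $L$, the non-Archimedean K-energy $M$ and the norm $I-J$ are given by (see \cite{BHJ, DR, SD})
\begin{align}
L^2\,M&=\sum_F\big(A_{X\times\PP^1}(F)-b_F\big)F\cdot\cL^2+K\cdot\cL^2-\tfrac13\cL^3,\label{MNA}\\
L^2\,(I-J)&=L\cdot\cL^2-\tfrac23\cL^3.\label{INA}
\end{align}
These numbers can be computed on any normal modification of $\cX$.

The class $L$ is \emph{uniformly K-stable} if $M\geq\delta(I-J)$ for some $\delta>0$ and all test configurations. This agrees with the usual definition for K\"ahler classes. Indeed, $I-J$ is comparable to $J$, and $M$ is at most the Donaldson-Futaki invariant, with equality after a base change. Also, any K\"ahler test configuration, pulled back to a projective modification of $X\times\PP^1$, is a limit of test configurations of the above kind.

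\begin{theo}[Trusiani \cite{Tr1, Tr2}]\label{T-YTD}
The class $L$ contains a cscK metric if and only if it is uniformly K-stable.
\end{theo}

When $X$ has no nonzero holomorphic vector field, this is Theorem A of the preprint \cite{Tr1} for rational classes and Theorem A of the preprint \cite{Tr2} in general. The ``only if'' part is due to \cite{BDL2, DR, SD}. When $X$ has a nonzero holomorphic vector field, both properties always hold, as we recall in the appendix.

\section{Test configurations on a surface}
An effective divisor $Z$ on a model $Y$ is \emph{admissible} if $P=L-Z$ is nef. For such $Z$ put
\[
e(Z)=\sum_{E\subset\supp Z}A(E)\,P\cdot E,\qquad v(Z)=Z\cdot P,\qquad m(Z)=2e(Z)+2K\cdot P-P^2 .
\]
These numbers do not change when $Z$ is pulled back to a higher model. We have $0\leq P^2\leq L\cdot P\leq L^2$. On divisors supported in a fixed curve, $e$ and $m$ are lower semicontinuous.

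A $\mu$-exceptional curve $E\not\subset\supp Z$ satisfies $0\leq P\cdot E=-Z\cdot E\leq0$. Hence
\begin{equation}\label{mB}
m(Z)=2(K_Y+D)\cdot P-P^2
\end{equation}
whenever $D$ is the union of $\supp Z$ and any set of $\mu$-exceptional curves. In particular $\cM(Z)=\int_0^\infty m(Z_\tau)d\tau$. We put $\|Z\|=\int_0^\infty v(Z_\tau)d\tau$. The aim of this section is the following.

\begin{theo}\label{T-dict}
The class $L$ is uniformly K-stable if and only if there is $\delta>0$ such that $\cM(Z)\geq\delta\|Z\|$ for every polygonal family.
\end{theo}

We first record two properties of $m$ for later use.

\begin{lemma}\label{L-trace}
Let $Z$ be admissible on $Y$ and let $\nu:Y\to Y_1$ be a morphism of models. Then $Z_1=\nu_*Z$ is admissible, and $P_1=L-Z_1$ satisfies $P_1^2\geq P^2$. Moreover:
\begin{enumerate}
\item if $\Delta\geq0$ is supported in $\supp Z_1$ and $(Y_1,\Delta)$ is log canonical, then $e(Z)\geq\Delta\cdot P_1$;
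\item if $\supp Z_1$ has simple normal crossings and $\ep\leq1$, then $m(Z)-\ep v(Z)\geq m(Z_1)-\ep v(Z_1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The class $\nu^*P_1$ is the projection of $P$ orthogonal to the $\nu$-exceptional curves. So $P_1$ is nef and $P_1^2\geq P^2$. The negativity lemma gives $Z\geq\nu^*Z_1$. Thus every component $E$ of $\nu^*\Delta$ lies in $\supp Z$. Its coefficient in $\nu^*\Delta$ is at most its log discrepancy over $Y_1$, which is at most $A(E)$. This proves the first statement.

For the second, let $D_1=\supp Z_1$ and let $D$ be the union of $\supp Z$ and all $\mu$-exceptional curves. Then $K_Y+D-\nu^*(K_{Y_1}+D_1)$ is effective. By \eqref{mB},
\[
m(Z)-m(Z_1)\geq P_1^2-P^2=v(Z)-v(Z_1)\geq0 .\qedhere
\]
\end{proof}

Write $|Z|$ for the sum of the coefficients of $Z$.

\begin{lemma}\label{L-small}
Given a reduced curve $D$ on a model, there is $\rho>0$ such that $m(Z)\geq v(Z)>0$ for every admissible $Z$ supported in $D$ with $0<|Z|\leq\rho$.
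\end{lemma}
\begin{proof}
If $Z$ is $\mu$-exceptional, then $v(Z)=-Z^2>0$ and $m(Z)=2e(Z)+v(Z)$. Otherwise $\supp Z$ contains a curve $E$ with $L\cdot E>0$. For small $Z$ we then have $P\cdot E>0$, so $v(Z)>0$. Also $m(Z)\geq2P\cdot E+2K\cdot P-P^2$. As $Z\to0$ the right hand side tends to $2L\cdot E$, while $v(Z)\to0$.
\end{proof}

Now let $(\fa,r)$ be a flag ideal with an exponent. Choose a model $Y$ on which all the $\fa_j$ become ideals of divisors supported in one simple normal crossing curve. Then $\fa$ is locally a monomial ideal on $Y\times\PP^1$. We divide its Newton polyhedra by $r$. At a general point of a component $E$, the polyhedron is $\{(x,\tau):\tau\geq0,\ x\geq z_E(\tau)\}$ for a convex piecewise affine function $z_E$ with rational data, which vanishes for large $\tau$. Put $Z_\tau=\sum z_E(\tau)E$.

At a node, the edges of all the slices $\{\tau=\mathrm{const}\}$ of the polyhedron have normals in a finite set of rational directions. We blow up nodes until the corresponding curves appear on $Y$. After this every slice is a translated quadrant, so the polyhedron at a node $E\cap E'$ is
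\begin{equation}\label{Newton}
\{(x,y,\tau):\ \tau\geq0,\ x\geq z_E(\tau),\ y\geq z_{E'}(\tau)\}.
\end{equation}

\begin{lemma}\label{L-flag}
The pair $(\fa,r)$ is a test configuration if and only if every $P_\tau=L-Z_\tau$ is nef. In this case $L^2M=\cM(Z)$ and $L^2(I-J)=2\|Z\|$.
\end{lemma}
\begin{proof}
We compute on the normalized blowup $\pi:\cY\to Y\times\PP^1$ of $\fa$, which is locally the toric variety of \eqref{Newton}. Its central fibre consists of a copy of $Y$, together with one divisor $F$ over $E\times\{0\}$ for each $E$ and each nonconstant affine piece of $z_E$.

Let $0=\tau_0<\tau_1<\cdots$ be the breakpoints of $Z$. The divisors $G_k=Z_{\tau_k}+\tau_k\cY_0-\cE$ on $\cY$ are effective. They have no common point, because the points $(z_E(\tau_k),z_{E'}(\tau_k),\tau_k)$ include all vertices of \eqref{Newton}. For every $k$,
\[
\cL+c\cY_0=P_{\tau_k}+(c-\tau_k)\cY_0+G_k .
\]
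If all $P_{\tau_k}$ are nef, a regularized maximum of the corresponding potentials shows that this class is nef for large $c$.

Conversely, suppose that it is nef. The copy of $Y$ does not meet $G_0$, so $P_0$ is nef. If $z_E$ has a corner at $\tau_k$, the edge $\{x=z_E(\tau_k),\ \tau=\tau_k\}$ defines a curve in $\cY_0$ which maps isomorphically to $E$ and does not meet $G_k$. Hence $P_{\tau_k}\cdot E\geq0$. The function $P_\tau\cdot E$ is concave wherever $z_E$ is affine, and nondecreasing once $z_E=0$. So it is nonnegative for all $\tau$. Therefore $P_\tau=P_0+(Z_0-Z_\tau)$ is nef.

The multiplicity of a monomial ideal in two variables is twice the area below its Newton polygon. Hence $\pi_*(\cE^2)=-2\sum_E(\int z_E)\,[E\times\{0\}]$, and for any class $H$ on $Y$,
\begin{equation}\label{HL}
H\cdot\cL^2=H\cdot\cE^2=-2\int_0^\infty H\cdot Z_\tau\,d\tau .
\end{equation}
For large and divisible $k$, the sheaf $\mathcal O(-k\cE)$ has no higher direct images, and its direct image is the ideal $\sum_jt^j\mathcal O_Y(-\lceil kZ_{j/k}\rceil)$. Riemann-Roch on $Y$ gives $\chi(\mathcal O(-k\cE))=\frac12k^3\int Z_\tau^2d\tau+O(k^2)$. Thus $-\cE^3=3\int Z_\tau^2d\tau$, and
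\begin{equation}\label{L3}
\cL^3=3\int_0^\infty(P_\tau^2-L^2)\,d\tau .
\end{equation}

Fix $E$ and write $\{z_E>0\}=[0,t_E)$. A divisor $F$ over $E\times\{0\}$ is monomial, so $A_{X\times\PP^1}(F)-b_F=A(E)\ord_F(E\times\PP^1)$. These divisors therefore contribute $A(E)\big(\pi^*(E\times\PP^1)-\tilde E\big)\cdot\cL^2$ to the sum in \eqref{MNA}, where $\tilde E$ is the strict transform of $E\times\PP^1$. On $E\times\PP^1$ the ideal is $t^{rt_E}$ times an ideal cosupported at the nodes, whose Newton polygons are the faces $\{x=0\}$ of \eqref{Newton}, translated by $t_E$. So
\[
\tilde E\cdot\cL^2=-2t_EL\cdot E-2\int_{t_E}^\infty Z_\tau\cdot E\,d\tau .
\]
By \eqref{HL} with $H=E$, the contribution is $2A(E)\int_0^{t_E}P_\tau\cdot E\,d\tau$. Hence the sum in \eqref{MNA} is $2\int e(Z_\tau)d\tau$. Both formulas now follow from \eqref{HL}, \eqref{L3} and \eqref{norm}.
\end{proof}

We can now prove Theorem \ref{T-dict}.
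\begin{proof}
The ``if'' part follows from Lemma \ref{L-flag}. Conversely, suppose $M\geq\delta(I-J)$ for all test configurations. Let $Z$ be a polygonal family with breakpoints $0=\tau_0<\dots<\tau_l$, where $\tau_l$ is its first zero. Passing to a higher model, we may assume that $\supp Z_0$ and the exceptional curves together have simple normal crossings.

Suppose first that all $\tau_k$ and $Z_{\tau_k}$ are rational. For divisible $r$ put $\fa=\sum_kt^{r\tau_k}\mu_*\mathcal O(-rZ_{\tau_k})$. The line bundles $\mathcal O(-rZ_{\tau_k})$ are nonnegative on the exceptional curves, hence generated over $X$ \cite{Lipman}. So $\fa$ has the Newton polyhedra \eqref{Newton}, and Lemma \ref{L-flag} gives $\cM(Z)\geq2\delta\|Z\|$.

In general, let $G\geq0$ be an exceptional divisor such that $L-G$ is K\"ahler. Let $D_k$ be the sum of the non-exceptional components of $\supp Z_\tau$ for $\tau_{k-1}<\tau<\tau_k$. Choose $\eta>0$ such that all $L-G-\eta D_k$ are K\"ahler, and put
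\[
Z^\ep_\tau=(1-\ep)Z_\tau+\frac\ep l\sum_{k=1}^l\Big(1-\frac\tau{\tau_k}\Big)_+(G+\eta D_k).
\]
The classes $L-Z^\ep_{\tau_k}$ are K\"ahler for $k<l$, and each coefficient of $Z^\ep$ has a strict corner at every $\tau_k>0$ in its closed support. These conditions are open. So we may perturb the $\tau_k$ and the nonzero coefficients of the $Z^\ep_{\tau_k}$ to rational numbers. On the $k$-th piece of all these families, \eqref{mB} holds with the same $D$, namely $D_k$ plus the exceptional curves. Hence $\cM$ and $\|\cdot\|$ pass to the limit.
\end{proof}

\section{Compactness of destabilizing families}
A \emph{convex family} on a reduced curve $D\subset Y$ is a family $(Z_\tau)_{\tau\geq0}$ of admissible divisors supported in $D$ whose coefficients are continuous, convex and nonincreasing. Then $P_\tau^2$ is nondecreasing. Let $W$ be an admissible divisor supported in $D$, and let $\rho$ be as in Lemma \ref{L-small}. We denote by $\cC(W)$ the set of convex families on $D$ with
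\[
Z_0\leq W,\qquad |Z_1|\leq\rho .
\]
For these families $m(Z_\tau)\geq0$ when $\tau\geq1$. Also $m\geq-L^2$, since $K$ is pseudoeffective. So $\cM(Z)=\int m(Z_\tau)d\tau\in(-\infty,+\infty]$ is defined.

\begin{theo}\label{T-comp}
Given a compact set of normalized K\"ahler classes, there are $c_0>0$ and a finite list of reduced curves in $X$ with the following property. Suppose that $L$ belongs to the set and is not uniformly K-stable. Then on the total transform $D$ of a curve of the list in its minimal log resolution $Y$, there are an admissible $W$ with $(L-W)^2\geq c_0$ and a nonzero minimizer $Z$ of $\cM$ on $\cC(W)$. It satisfies $\cM(Z)\leq0$.
\end{theo}

All constants in the next three lemmas are uniform for $L$ in the given compact set.

\begin{lemma}\label{L-curve}
Let $Y$ be obtained from $X$ by $k$ blowups, and let $P$ be a class on $Y$ with $P^2\geq c_0>0$ and $0<L\cdot P\leq L^2$. Put $c=c_0/(2L^2)$. Then the strict transform $\tilde C$ of any reduced curve $C\subset X$ satisfies
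\[
P\cdot\tilde C\geq c\,L\cdot C-(k+3)C_1L^2 .
\]
\end{lemma}
\begin{proof}
We have $(P-cL)^2>0$ and $(P-cL)\cdot P>0$, so $P-cL$ is big. Let $\sum a_EE$ be its negative part. Then $\sum a_EL\cdot E\leq L^2$. For a component $\Gamma$ of $C$, adjunction and \eqref{C1} give
\[
-\tilde\Gamma^2\leq2+K_Y\cdot\tilde\Gamma\leq(k+3)C_1L\cdot\Gamma .
\]
Hence $P\cdot\tilde\Gamma\geq cL\cdot\Gamma-(k+3)C_1a_{\tilde\Gamma}L\cdot\Gamma$. Now sum over $\Gamma$.
\end{proof}

\begin{lemma}[Degree bound]\label{L-degree}
There are positive constants $\ep_0\leq1$, $c_0$ and $d_0$ such that every admissible $Z$, on any model, with $m(Z)<\ep_0v(Z)$ satisfies
\[
P^2\geq c_0,\qquad L\cdot C\leq d_0,\qquad\text{where } C=\supp\mu_*Z .
\]
\end{lemma}
\begin{proof}
Adding to $Z$ a closed positive current in the class $P$, we get the pullback of a closed positive current in the class $L$. By Skoda's theorem, with $C_0=C_1L^2$,
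\begin{equation}\label{Skoda}
\ord_EZ\leq C_0A(E),\qquad\text{and so}\qquad v(Z)\leq C_0e(Z).
\end{equation}
Take $\ep_0\leq\min(1,1/C_0)$. Since $K\cdot P\geq0$, the hypothesis gives $e(Z)<P^2$. By the Hodge index theorem,
\[
0<L\cdot P=v(Z)+P^2\leq(1+C_0)P^2\leq(1+C_0)\frac{(L\cdot P)^2}{L^2}.
\]
Hence $P^2\geq L^2/(1+C_0)^2$, which is the first assertion.

For the second, let $d=L\cdot C$, let $c$ be as in Lemma \ref{L-curve}, and put $\eta=c/(2L^2)$. We may assume $\eta d\geq2$. Starting from $X$, blow up points at which the strict transform of $C$ has multiplicity greater than $\eta d$, until there are none. Call the resulting model $Y_1$, and let $\nu_1,\dots,\nu_k$ be the multiplicities at the centres. The curve $C$ has at most $C_1d$ components, so the genus formula gives
\[
\tfrac12k\eta^2d^2\leq\sum\nu_i(\nu_i-1)\leq C^2+K\cdot C+2C_1d\leq\frac{d^2}{L^2}+3C_1d .
\]
Thus $k\leq k_0$ with $k_0$ independent of $d$. We may assume that $Z$ lives on a model above $Y_1$. The pair $(Y_1,\tilde C/(\eta d))$ is log canonical, because its multiplicities are at most one. Lemmas \ref{L-curve} and \ref{L-trace} give
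\[
cd-(k_0+3)C_1L^2\leq P_1\cdot\tilde C\leq\eta d\,e(Z)\leq\eta dL^2=\tfrac12cd .
\]
This bounds $d$.
\end{proof}

Curves of bounded degree may move in families, but we only need their numerical data. If $Y$ is obtained by $k$ blowups, we identify $H^{1,1}(Y,\RR)$ with $H^{1,1}(X,\RR)\oplus\RR^k$ by means of the total transforms of the exceptional curves.

\begin{lemma}\label{L-type}
Consider the minimal log resolutions $Y$ of the reduced curves of degree at most $d_0$, with reduced total transforms $D=\sum_{i=1}^nE_i$. They fall into finitely many types with the following property. The type determines $k$, $n$, the classes of the $E_i$, and a finite set $\Sigma$ of classes such that, for $Z\geq0$ supported in $D$ with $P^2\geq c_0$ and $L\cdot P>0$, the class $P=L-Z$ is nef if and only if it is nonnegative on $\Sigma$.
\end{lemma}
\begin{proof}
The genus formula bounds the number of blowups needed to make the strict transform smooth. Its intersection numbers with the exceptional curves are then bounded, which bounds the number of further blowups. So $k$ and $n$ are bounded. The class $P$ is big, so it is nef if it is nonnegative on all curves. By Lemma \ref{L-curve} it is enough to test irreducible curves of degree at most some $d_1\geq d_0$, the exceptional curves included. Let $\Sigma$ be the set of their classes.

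Curves of bounded degree on $X$ represent finitely many classes, and they have bounded multiplicities by \eqref{C1}. So $\Sigma$ is a subset of a finite set which depends only on $k$. It contains the classes of the $E_i$. This leaves finitely many possibilities.
\end{proof}

We now prove Theorem \ref{T-comp}.
\begin{proof}
The list consists of one curve of each type. By Theorem \ref{T-dict} there are polygonal families $Z^j$ and positive numbers $\ep_j\to0$, $\ep_j\leq\ep_0$, with
\begin{equation}\label{neg}
\int_0^\infty(m-\ep_jv)(Z^j_\tau)\,d\tau<0 .
\end{equation}
Choose a time at which the integrand is negative, close to the infimum of such times, and discard the part of the family before it. This preserves \eqref{neg}, and now Lemma \ref{L-degree} applies to $Z^j_0$. Pass to a model above the minimal log resolution of $\supp\mu_*Z^j_0$, and push the family down to that resolution. By Lemma \ref{L-trace}, both \eqref{neg} and the bound $(P^j_\tau)^2\geq c_0$ persist. Along a subsequence the type is constant. By Lemma \ref{L-type} and \eqref{mB}, we may then regard all $Z^j$ as families on one pair $(Y,D)$ from the list.

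By Lemma \ref{L-small} and \eqref{neg}, $|Z^j_0|>\rho$. Rescale $\tau$ so that $|Z^j_1|=\rho$. The coefficients are bounded by \eqref{Skoda}. So a subsequence converges pointwise on $(0,\infty)$ to a convex family $Z^\infty$, which we extend to $\tau=0$ by continuity. Put $W=Z^\infty_0$. Then $(L-W)^2\geq c_0$ and $|Z^\infty_1|=\rho$. The integrands in \eqref{neg} are uniformly bounded below on $[0,1]$ and nonnegative on $[1,\infty)$. By Fatou's lemma and the lower semicontinuity of $m$, we get $\cM(Z^\infty)\leq0$.

The same compactness argument shows that $\cM$ attains its minimum on $\cC(W)$. If the minimum is negative, every minimizer is nonzero. If it is zero, $Z^\infty$ is a nonzero minimizer.
\end{proof}

\section{Minimizing families}
We now show that the minimizer can be taken polygonal.

\begin{theo}\label{T-reg}
Let $D\subset Y$ have $n$ components, let $W$ be admissible and supported in $D$ with $(L-W)^2>0$, and let $Z\neq0$ minimize $\cM$ on $\cC(W)$. Then there is a polygonal family on $D$ with at most $(n+2)3^n$ affine pieces, the same initial divisor $Z_0$, and the same value of $\cM$.
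\end{theo}

Write $Z_\tau=\sum z_E(\tau)E$. Cut $(0,\infty)$ at $\tau=1$ and at the first zero of each $z_E$. This leaves at most $n+2$ open intervals. Let $I$ be an open subinterval of one of them. The support $D_I$ of $Z_\tau$ is constant on $I$, and with $B=K_Y+D_I$ we have
\begin{equation}\label{square}
m(Z_\tau)=2B\cdot P_\tau-P_\tau^2=B^2-(P_\tau-B)^2 .
\end{equation}
Suppose that a family of divisors has convex coefficients and agrees with $Z$ outside $[a,b]\subset I$. Then it is nonincreasing, and on $[a,b]$ it lies between $Z_b$ and $Z_a$, so its support there is $D_I$. If it is admissible, it belongs to $\cC(W)$ and \eqref{square} applies to it. All our competitors are of this kind.

Let $\cN$ be the set of components $E$ of $D_I$ with $P_\tau\cdot E=0$ for all $\tau\in I$. It is negative definite, since $P_\tau^2>0$. For any other component $E$ of $D_I$, let $\bar E$ be its projection onto $\cN^\perp$. It is an effective divisor, and $\bar E\cdot F\geq0$ for every irreducible curve $F\neq E$. On $I$ we have
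\begin{equation}\label{reduce}
Z_\tau=\sum_{E\notin\cN}z_E(\tau)\bar E+R,\qquad
P_\tau\cdot E=P_\tau\cdot\bar E=L\cdot\bar E-\sum_{F\notin\cN}z_F(\tau)\,\bar E\cdot\bar F ,
\end{equation}
where $R$ is supported on $\cN$ and independent of $\tau$. Since $\bar E\cdot\bar F\geq0$ for $F\neq E$,
\begin{equation}\label{concave}
P_\tau\cdot E+z_E(\tau)\bar E^2\quad\text{is concave on } I .
\end{equation}
Let $\cS=\cS(I)$ be the set of components $E\notin\cN$ of $D_I$ for which $z_E$ is not affine on $I$. This set can only shrink when $I$ does. For $E\in\cS$, let $J_E\subset I$ be the convex hull of the support of the measure $z_E''$ on $I$.

\begin{lemma}\label{L-passive}
If $E\in\cS$ and $B\cdot\bar E\leq0$, then $P_\tau\cdot E=0$ in the interior of $J_E$.
\end{lemma}
\begin{proof}
Let $\sigma$ be an interior point of $J_E$. Choose $a<\sigma<b$ in $I$ such that $z_E''$ has positive mass in both $(a,\sigma)$ and $(\sigma,b)$. On $[a,b]$ let $y$ be the maximum of the right tangent line of $z_E$ at $a$, its left tangent line at $b$, and, if $\bar E^2<0$, the function $z_E+(P_\tau\cdot E)/\bar E^2$. By \eqref{concave}, $y$ is convex. Also $y\leq z_E$, and the two functions have the same values and one-sided slopes at $a$ and $b$.

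Put $f=z_E-y$ on $[a,b]$ and $f=0$ elsewhere, and let $Z'=Z-f\bar E$. By \eqref{reduce} its coefficients are convex. The class $P'=P+f\bar E$ is nonnegative on every curve other than $E$, and on $E$ by the choice of $y$. So $Z'$ is a competitor, and
\[
m(Z'_\tau)-m(Z_\tau)=f\,\big(2B\cdot\bar E-P_\tau\cdot E-P'_\tau\cdot E\big)\leq-f\,P_\tau\cdot E .
\]
If $P_\sigma\cdot E>0$, then $f(\sigma)>0$, and $\cM(Z')<\cM(Z)$. This is a contradiction.
\end{proof}

\begin{lemma}\label{L-active}
If $B\cdot\bar F>0$ for all $F\in\cS$, then $(P_\tau-B)\cdot\bar E=0$ in the interior of $J_E$ for every $E\in\cS$.
\end{lemma}
\begin{proof}
Fix $E\in\cS$ such that $J_E$ is not a point, and put $g(\tau)=(P_\tau-B)\cdot\bar E$. Let $f$ be a continuous function with compact support in $I$ such that $z_E+sf$ is convex for small $s\geq0$. We claim that
\begin{equation}\label{EL}
\int_Ifg\,d\tau\geq0 .
\end{equation}

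The family $\tilde Z=Z+sf\bar E$ has convex coefficients by \eqref{reduce}. The class $\tilde P_\tau=L-\tilde Z_\tau$ is big, since $\tilde Z_\tau\leq W$, but it need not be nef. Let $\tilde P_\tau=P'_\tau+N_\tau$ be its Zariski decomposition. Then $Z'_\tau=\tilde Z_\tau+N_\tau$ is the least admissible divisor above $\tilde Z_\tau$. Admissible divisors form a convex set, so $Z'$ has convex coefficients. It agrees with $Z$ off $\supp f$. Thus $Z'$ is a competitor, and $N_\tau$ is supported in $D_I$.

Let $F$ be a component of $D_I$ outside $\cN\cup\cS$. Then $P_\tau\cdot F$ is concave by \eqref{concave}, nonnegative, and not identically zero. So it is positive on $I$. By continuity of the Zariski decomposition, $P'_\tau\cdot F>0$ on $\supp f$ for small $s$, and $F$ does not occur in $N_\tau$.

Next let $F\in\cN$. Then $\tilde P_\tau\cdot F=0$, so $P'_\tau\cdot F=-N_\tau\cdot F$. If $F$ occurs in $N_\tau$, the left hand side is zero. If not, the left hand side is nonnegative and the right hand side is nonpositive. In both cases $N_\tau\cdot F=0$.

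It follows that $N_\tau$ is a nonnegative combination of the $\bar F$ with $F\in\cS$, so $B\cdot N_\tau\geq0$. Since $P_\tau'^2\geq\tilde P_\tau^2$, we obtain
\[
m(Z'_\tau)\leq2B\cdot\tilde P_\tau-\tilde P_\tau^2=m(Z_\tau)+2sfg-s^2f^2\bar E^2 .
\]
The minimality of $Z$ now gives \eqref{EL}.

Let $\lambda=z_E''$, and choose $\Phi\in C^2(I)$ with $\Phi''=g$. Then \eqref{EL} says that $\int\Phi\,d\beta\geq0$ for every compactly supported signed measure $\beta$ on $I$ which annihilates affine functions and is bounded below by a multiple of $-\lambda$. First take $\beta=\pm h\lambda$, where $h$ is bounded, compactly supported and $\lambda$-orthogonal to affine functions. This shows that $\Phi$ agrees with an affine function on $\supp\lambda$. Subtracting it, we may assume $\Phi=0$ on $\supp\lambda$. Next take $\beta=\delta_\sigma+h\lambda$ with $\sigma\in I$. A suitable $h$ exists because $\supp\lambda$ has at least two points. This shows that $\Phi\geq0$ on $I$.

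Let $(a,b)$ be a component of $J_E\setminus\supp\lambda$. The points $a,b\in I$ are zeros of $\Phi\geq0$, so $\Phi'$ vanishes there too. On $(a,b)$ the function $z_E$ is affine, so $g$ is concave by \eqref{concave}. It is also Lipschitz on $[a,b]$. Integrating by parts twice,
\[
\int_a^bg^2\,d\tau=\int_a^b\Phi''g\,d\tau=\int_{(a,b)}\Phi\,g''\leq0 .
\]
So $g=0$ and $\Phi=0$ on $(a,b)$. Hence $\Phi$ vanishes on all of $J_E$, and $g=\Phi''$ vanishes in its interior.
\end{proof}

We now prove Theorem \ref{T-reg}.
\begin{proof}
Call $I$ \emph{good} if, for all $a<b$ in $I$, replacing $Z$ on $[a,b]$ by its affine interpolation does not change the function $m(Z_\tau)$. If $\cS$ is empty, then $Z$ is affine on $I$ by \eqref{reduce}, so $I$ is good. If not, we claim that $I$ can be cut into at most three intervals, each of which is good or has a smaller set $\cS$.

Suppose that Lemma \ref{L-passive} applies to some $E$. Cut $I$ at the ends of $J_E$. On the middle interval $E$ belongs to $\cN$, and on the other two $z_E$ is affine.

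Otherwise Lemma \ref{L-active} applies. Let $J$ be the interior of $\bigcap_{E\in\cS}J_E$. On each side of $J$, some $z_E$ with $E\in\cS$ is affine. If $J$ is empty, a single cut produces two intervals with this property. It remains to see that $J$ is good. Let $\hat P_\tau$ be the affine interpolation of $P_\tau$ on $[a,b]\subset J$. Both $P_\tau-B$ and $\hat P_\tau-B$ are orthogonal to all $\bar E$ with $E\in\cS$. Their difference is a combination of these $\bar E$ by \eqref{reduce}. So they have the same square, and \eqref{square} proves the claim.

By induction, $(0,\infty)$ is cut into at most $(n+2)3^n$ good intervals. On the unbounded one, letting $b\to\infty$ in the definition shows that $m(Z_\tau)$ is constant. The constant is zero because $\cM(Z)$ is finite. This interval lies in $[1,\infty)$, so $Z_\tau=0$ there by Lemma \ref{L-small}. On each bounded interval, replace $Z$ by the affine interpolation of its values at the ends. By continuity this does not change \eqref{square} in the interior. The result is the required polygonal family.
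\end{proof}

Theorem \ref{T-1} follows.
\begin{proof}
If $L$ contains a cscK metric, Theorems \ref{T-YTD} and \ref{T-dict} give $\cM(Z)\geq\delta\|Z\|$ for every polygonal family. Here $\|Z\|>0$ by Lemma \ref{L-small}. If $L$ contains no cscK metric, Theorems \ref{T-YTD}, \ref{T-comp} and \ref{T-reg} give a polygonal family with $\cM\leq0$. It has a bounded number of pieces, it lives on a pair $(Y,D)$ from a finite list, and it satisfies $P_0^2\geq c_0$.

Such a family is determined by its breakpoints and its values at them. By Lemma \ref{L-type}, the conditions on these parameters and on $L$ are semialgebraic. Once we prescribe which of the values vanish, $\cM$ is a polynomial in the parameters and $L$. The normalization of a K\"ahler class is a rational function of the class. So the last assertion follows from the Tarski-Seidenberg theorem.
\end{proof}

\section{Proof of Theorems \ref{T-2} and \ref{T-3}}
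In this section $X$ is minimal, so $K$ is nef. Put $\Lambda=L-K$. By \eqref{norm},
\[
\Lambda^2=K^2\geq0,\qquad \Lambda\cdot L>0,
\]
so $\Lambda$ lies in the closure of the positive cone and is pseudoeffective.

For a negative definite curve $C\subset X$, let $\Delta_C$ be the divisor supported on $C$ such that $K+\Delta_C\in C^\perp$. By the negativity lemma, $\Delta_C\geq0$ and $K+\Delta_C$ is nef. The curve $C$ is log canonical exactly when the pair $(X,\Delta_C)$ is \cite[\S4.1]{KM}. If $C'\subset C$, the negativity lemma gives $\Delta_{C'}\leq\Delta_C$. So a subcurve of a log canonical curve is log canonical.

We shall also use the following observation. If $B$ and $P$ are nef and $P^2>2B\cdot P$, then $(P-B)^2>B^2\geq0$ and $(P-B)\cdot P>0$. Hence $P-B$ lies in the positive cone.

\begin{lemma}\label{L-pos}
If the negative part of $\Lambda$ has log canonical support, then $m(Z)\geq0$ for every admissible divisor $Z$ on every model.
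\end{lemma}
\begin{proof}
Put $V=\mu_*Z$ and $P=L-V$. Consider the effective divisors $R$ on $X$ such that $\Lambda-R$ is nonnegative on every component of $V$. The negative part of $\Lambda$ is one of them, and they form a closed set which is stable under coefficientwise minimum. Let $R$ be the least one and put $C=\supp R$. Then $C$ is negative definite and log canonical. By minimality, $C\subset\supp V$ and $\Lambda-R\in C^\perp$.

We denote projection onto $C^\perp$ by a bar. Thus $\bar\Lambda=\Lambda-R$, and $B=\bar K=K+\Delta_C$ is nef. Lemma \ref{L-trace} with $\Delta=\Delta_C$ gives
\[
m(Z)\geq2B\cdot P-P^2\geq2B\cdot\bar P-\bar P^2 .
\]
Suppose that $m(Z)<0$. Then $Q=\bar P-B=\bar\Lambda-\bar V$ lies in the positive cone and $Q^2>B^2$. We show that, on the contrary,
\begin{equation}\label{chain}
Q^2\leq\bar\Lambda^2\leq B^2 .
\end{equation}

We have $\bar\Lambda\cdot\bar V=\bar\Lambda\cdot V\geq0$. If $\bar V^2\leq0$, the first inequality follows by expanding $(\bar\Lambda-\bar V)^2$. If $\bar V^2>0$, the effective class $\bar V$ lies in the positive cone, and the inequality follows by expanding $(Q+\bar V)^2$.

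For a component $\Gamma$ of $C$ we have $(R-\Delta_C)\cdot\Gamma=L\cdot\Gamma>0$. So $R\leq\Delta_C$, and
\[
\bar\Lambda^2=\Lambda^2-\Lambda\cdot R\leq K^2+K\cdot R\leq K^2+K\cdot\Delta_C=B^2 .
\]
This proves \eqref{chain}.
\end{proof}

We now prove Theorem \ref{T-2}.
\begin{proof}
Under the hypothesis of Lemma \ref{L-pos}, the integrand of $\cM$ is nonnegative for every polygonal family. It is positive just before the family vanishes, by Lemma \ref{L-small}. So Theorem \ref{T-1} gives a cscK metric. This proves the second assertion and the ``if'' part of the first.

Now let $C$ be a connected negative definite curve which is not log canonical. Let $Y$ be its minimal log resolution and $D$ its reduced total transform. Write $K_Y+D=\mu^*(K+\Delta_C)+\sum a_EE$, where the sum is over the components of $D$. Some coefficient $a_{E_0}$ is negative. Let $V$ be the divisor supported on $D$ with $V\cdot E_0=-1$ and $V\cdot E=0$ for the other components. It is effective, its support is $D$ because $D$ is connected, and
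\[
(K_Y+D)\cdot V=-a_{E_0}>0 .
\]

Let $\omega$ be a K\"ahler class and $\bar\omega$ its projection onto $C^\perp$. For $\ep\geq0$ let $L_\ep$ be the positive multiple of $\bar\omega+\ep\omega$ which satisfies \eqref{norm}. It is K\"ahler for $\ep>0$. On $Y$, the nef class $\bar\omega$ is the sum of a K\"ahler class and an effective divisor with support $D$. Since $V$ is nonpositive on the components of $D$, there is $x_0>0$ such that $L_\ep-xV$ is nef for $0\leq x\leq x_0$ and small $\ep$. With respect to $L_\ep$, and for $0<x\leq x_0$,
\[
m(xV)=2D\cdot L_\ep+2x(L_\ep-K_Y-D)\cdot V-x^2V^2 .
\]
As $\ep\to0$ this converges uniformly to $2a_{E_0}x-x^2V^2$, which is negative on $(0,x_0]$ if $x_0$ is small. So the family $x_0(1-\tau)_+V$ has $\cM<0$ for small $\ep>0$, and $L_\ep$ contains no cscK metric.
\end{proof}

Finally we prove Theorem \ref{T-3}.
\begin{proof}
For a negative curve $\Gamma$ of genus $g$, write $\ell=L\cdot\Gamma$, $q=-\Gamma^2$ and $\kappa=2g-2$. Put
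\[
m_\Gamma(x)=2\ell-2(\kappa-\ell)x+qx^2,\qquad
G_\Gamma(c)=\int_0^cm_\Gamma\,dx=c\Big(2\ell-(\kappa-\ell)c+\frac{qc^2}3\Big).
\]
Inequality \eqref{wall} says exactly that $G_\Gamma(c)>0$ for all $c>0$.

Suppose that \eqref{wall} fails for $\Gamma$. Then $g\geq2$. Let $c$ be the first positive zero of $G_\Gamma$, so that $m_\Gamma(c)\leq0$. The class $B=K+\Gamma$ is nef with $B^2>0$, and $m_\Gamma(x)=B^2-(L-x\Gamma-B)^2$. Hence $Q=L-c\Gamma-B$ has positive square. It has the same projection onto $\Gamma^\perp$ as $\Lambda$, so it lies in the positive cone. Then so does $L-c\Gamma=Q+B$. This class is positive on all negative curves, so it is nef. The family $c(1-\tau)_+\Gamma$ has $\cM=G_\Gamma(c)/c=0$, and there is no cscK metric.

Conversely, assume \eqref{wall} for all $\Gamma$, and suppose that a polygonal family has $\cM(Z)\leq0$. By Lemma \ref{L-small}, $m(Z_\tau)$ is negative somewhere. Discarding an initial interval on which it is nonnegative, we may assume that it is negative for arbitrarily small $\tau$.

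Write $\mu_*Z_\tau=V_\tau+\sum z_\Gamma(\tau)\Gamma$, where the sum is over the negative curves and $V_\tau$ is supported on the other curves. Then $V_\tau$ is nef. Put $\theta_\Gamma=1$ if $g\geq1$, and $\theta_\Gamma=1-2/q$ if $g=0$. The class
\[
B_\tau=K+\sum_{z_\Gamma(\tau)>0}\theta_\Gamma\Gamma
\]
is nef. With $Q_\tau=L-\mu_*Z_\tau-B_\tau$, Lemma \ref{L-trace} gives $m(Z_\tau)\geq B_\tau^2-Q_\tau^2$. So $Q_\tau$ is big for arbitrarily small $\tau$. It changes by an effective divisor as $\tau$ increases, so it is big for all $\tau>0$. Therefore $Q_\tau^2\leq(Q_\tau+V_\tau)^2$, and
\[
m(Z_\tau)\geq B_\tau^2-(Q_\tau+V_\tau)^2
=\sum_{z_\Gamma>0}\Big(2\theta_\Gamma\ell+2(\ell-B_\tau\cdot\Gamma)z_\Gamma+qz_\Gamma^2\Big).
\]
If $g=0$, then $B_\tau\cdot\Gamma=0$ and the corresponding term is positive. If $g\geq1$, the term is $m_\Gamma(z_\Gamma)$. Let $u$ be the inverse function of $z_\Gamma$. It is convex and strictly decreasing, so $-u'$ is a positive nonincreasing step function. Hence
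\[
\int_{\{z_\Gamma>0\}}m_\Gamma(z_\Gamma)\,d\tau=\int_0^{z_\Gamma(0)}m_\Gamma(x)\,(-u'(x))\,dx
\]
is a positive combination of values of $G_\Gamma$, and is positive. At least one curve $\Gamma$ occurs, because $m(Z_\tau)$ is negative somewhere. So $\cM(Z)>0$, a contradiction. By Theorem \ref{T-1}, the class $L$ contains a cscK metric.
\end{proof}

\section{Appendix}
Suppose that $X$ has a nonzero holomorphic vector field. We recall why every normalized class $L$ is then uniformly K-stable and contains a cscK metric.

The vector field has no zeros, because $X$ is not uniruled. A curve of negative self-intersection is rigid, so it would be an orbit of the flow. The flow would then give its normal bundle a holomorphic connection, which forces the degree to be zero. Thus $X$ has no negative curves. It follows that $K$ is nef, and so is the class $\Lambda=L-K$ of Section 6.

For $\ep>0$ the class $T=K+\ep L$ is K\"ahler, and so is
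\[
\frac{2T\cdot L}{L^2}\,L-T=\Lambda+\ep L .
\]
By \cite{Chen}, the J-equation for the pair $(L,T)$ has a solution, and the corresponding energy $\mathcal J^T$ is bounded below on K\"ahler potentials in $L$. Up to a bounded term, the K-energy equals the entropy plus $\mathcal J^T-\ep(I-J)$, where $I$ and $J$ are now Aubin's functionals. By the positivity of Tian's $\alpha$-invariant, the entropy is at least $a(I-J)-C$ for some $a>0$. Taking $\ep<a$ shows that the K-energy is coercive, as in \cite{LSY}. Coercivity implies the existence of a cscK metric by \cite{CC}, and uniform K-stability by \cite{DR, SD}.

\begin{thebibliography}{99}
\bibitem{ACGT} V. Apostolov, D. Calderbank, P. Gauduchon, C. T{\o}nnesen-Friedman, \emph{Extremal K\"ahler metrics on projective bundles over a curve}, Adv. Math. 227 (2011).
\bibitem{BDL1} R. Berman, T. Darvas, C. H. Lu, \emph{Convexity of the extended K-energy and the large time behavior of the weak Calabi flow}, Geom. Topol. 21 (2017).
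\bibitem{BDL2} R. Berman, T. Darvas, C. H. Lu, \emph{Regularity of weak minimizers of the K-energy and applications to properness and K-stability}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem{Boucksom} S. Boucksom, \emph{Divisorial Zariski decompositions on compact complex manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 37 (2004).
\bibitem{BHJ} S. Boucksom, T. Hisamoto, M. Jonsson, \emph{Uniform K-stability, Duistermaat-Heckman measures and singularities of pairs}, Ann. Inst. Fourier 67 (2017).
\bibitem{BJ} S. Boucksom, M. Jonsson, \emph{On the Yau-Tian-Donaldson conjecture for weighted cscK metrics}, arXiv:2505.19016.
\bibitem{Calabi} E. Calabi, \emph{Extremal K\"ahler metrics}, Seminar on Differential Geometry, Ann. of Math. Stud. 102 (1982).
\bibitem{Chen} X. X. Chen, \emph{On the lower bound of the Mabuchi energy and its application}, Int. Math. Res. Not. (2000).
\bibitem{CC} X. X. Chen, J. Cheng, \emph{On the constant scalar curvature K\"ahler metrics (II): existence results}, J. Amer. Math. Soc. 34 (2021).
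\bibitem{CH} X. X. Chen, W. Y. He, \emph{The Calabi flow on K\"ahler surfaces with bounded Sobolev constant (I)}, Math. Ann. 354 (2012), arXiv:0710.5159.
\bibitem{DZ} T. Darvas, K. Zhang, \emph{A YTD correspondence for constant scalar curvature metrics}, arXiv:2509.15173.
\bibitem{DMS} V. Datar, R. Mete, J. Song, \emph{Minimal slopes and bubbling for complex Hessian equations}, preprint (2023).
\bibitem{DR} R. Dervan, J. Ross, \emph{K-stability for K\"ahler manifolds}, Math. Res. Lett. 24 (2017).
\bibitem{Do1} S. K. Donaldson, \emph{Scalar curvature and stability of toric varieties}, J. Differential Geom. 62 (2002).
\bibitem{Do2} S. K. Donaldson, \emph{Constant scalar curvature metrics on toric surfaces}, Geom. Funct. Anal. 19 (2009).
\bibitem{Hattori} M. Hattori, \emph{A decomposition formula for J-stability and its applications}, arXiv:2103.04603.
\bibitem{KS} S. Khalid, Z. Sj\"ostr\"om Dyrefelt, \emph{The set of destabilizing curves for deformed Hermitian Yang-Mills and Z-critical equations on surfaces}, Int. Math. Res. Not. (2024).
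\bibitem{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.
\bibitem{Lamari} A. Lamari, \emph{Le c\^one k\"ahl\'erien d'une surface}, J. Math. Pures Appl. 78 (1999).
\bibitem{Li} C. Li, \emph{Geodesic rays and stability in the cscK problem}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
\bibitem{LSY} H. Li, Y. Shi, Y. Yao, \emph{A criterion for the properness of the K-energy in a general K\"ahler class}, Math. Ann. 361 (2015).
\bibitem{LWZ} H. Li, B. Wang, K. Zheng, \emph{Long-time existence of the Calabi flow on K\"ahler surfaces with bounded Sobolev constants}, arXiv:2610.05217.
\bibitem{Lipman} J. Lipman, \emph{Rational singularities, with applications to algebraic surfaces and unique factorization}, Publ. Math. IH\'ES 36 (1969).
\bibitem{Liu} J. Liu, \emph{Disproof of the Yau-Tian-Donaldson conjecture}, arXiv:2608.19301.
\bibitem{MW} P. Mesquita-Piccione, D. Witt Nystr\"om, \emph{A transcendental non-Archimedean Calabi-Yau theorem with applications to the cscK problem}, preprint (2025).
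\bibitem{Odaka} Y. Odaka, \emph{The GIT stability of polarized varieties via discrepancy}, Ann. of Math. 177 (2013).
\bibitem{PR} D. Panov, J. Ross, \emph{Slope stability and exceptional divisors of high genus}, Math. Ann. 343 (2009).
\bibitem{Ross} J. Ross, \emph{Unstable products of smooth curves}, Invent. Math. 165 (2006).
\bibitem{RT} J. Ross, R. Thomas, \emph{An obstruction to the existence of constant scalar curvature K\"ahler metrics}, J. Differential Geom. 72 (2006).
\bibitem{RW} J. Ross, D. Witt Nystr\"om, \emph{Analytic test configurations and geodesic rays}, J. Symplectic Geom. 12 (2014).
\bibitem{SD} Z. Sj\"ostr\"om Dyrefelt, \emph{K-semistability of cscK manifolds with transcendental cohomology class}, J. Geom. Anal. 28 (2018).
\bibitem{Tr1} A. Trusiani, \emph{A solution to the Yau-Tian-Donaldson conjecture through special Fujita approximations}, arXiv:2605.30063.
\bibitem{Tr2} A. Trusiani, \emph{On the transcendental Yau-Tian-Donaldson conjecture}, arXiv:2609.31089.
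\bibitem{Xia} M. Xia, \emph{Pluripotential-theoretic stability thresholds}, Int. Math. Res. Not. (2023).
\end{thebibliography}

\end{document}
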